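\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title{An averaging principle for stochastic reaction-diffusion equations across a phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an averaging principle for the stochastic FitzHugh--Nagumo system in space dimension $d\leq 3$, when the fast component is driven by space-time white noise and has a vanishing correlation length. No mixing condition is imposed, and the fast field may undergo a first order phase transition. The averaged equation is local and, in general, multivalued. The main tool is a logarithmic Sobolev inequality with small defect for the $\varphi^4_d$ measures. It holds at every temperature, uniformly in the volume, the external field and the ultraviolet cutoff.
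\end{abstract}

\section{Introduction}

Consider the planar system
\begin{equation}\label{ode}
\frac{dX_\e}{dt}=I-Y_\e,\qquad \frac{dY_\e}{dt}=\frac1\e\left(Y_\e-Y_\e^3+X_\e\right),
\end{equation}
where $I$ is a constant and $0<\e\ll1$. One would like to eliminate the fast variable $Y_\e$ and find a closed equation for the slow variable $X_\e$. For \eqref{ode} this cannot be done. When $X_\e$ is frozen near zero the fast equation has two stable equilibria, and the past decides which of them is occupied. For $|I|<1/\sqrt3$ this memory produces relaxation oscillations.

Noise erases the memory. If the fast motion is a diffusion whose time averages converge when the slow variable is frozen, the theorem of Khasminskii \cite{Kh} shows that the slow motion converges to the solution of an equation with averaged coefficients. Cerrai \cite{C09} and Cerrai and Freidlin \cite{CF} extended this principle to stochastic reaction-diffusion systems. Later work has covered polynomial nonlinearities \cite{C11}, rough coefficients \cite{CZ,RXY} and optimal rates \cite{Br,GSX}. In all these papers the diffusion of the fast component is accelerated together with its reaction, and the frozen fast motion mixes at a rate independent of $\e$. Its correlation length is then comparable with the size of the domain, and the averaged coefficients are nonlocal.

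The picture changes if the reaction is fast but the diffusion is not. The fast field then consists of a very large number of interacting regions, and it can have several phases. Its memory can survive the noise for times much longer than those under observation. It is natural to ask whether the averaging principle still holds, and with which averaged coefficient.

\medskip

We answer this question for the spatially extended version of \eqref{ode} on the torus $\mathbb T^d$, $d\leq3$. Formally, the system is
\begin{equation}\label{formal}
\left\{\begin{array}{l}
\displaystyle\frac{\partial u_\e}{\partial t}=\Delta u_\e+B(u_\e)-v_\e+G(u_\e)\frac{\partial w}{\partial t},\\[3mm]
\displaystyle\frac{\partial v_\e}{\partial t}=\frac1\e\left[\delta^2\Delta v_\e-\la v_\e^3-rv_\e+u_\e\right]+\sqrt{\frac{2\delta^d}{\e}}\;\Xi,
\end{array}\right.
\end{equation}
where $\Xi$ is a space-time white noise. We let $\delta=\delta(\e)$ go to zero \emph{at an arbitrary speed}. The choice $\delta^2=\e$ is the one in which only the reaction is fast. For $d=2,3$ the constant $r$ has to be renormalized (see \cite{BK} for local well-posedness of systems of this type). We therefore put the fast equation on a lattice and prove estimates that do not depend on the mesh.

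In the variables $t/\e$ and $\xi/\delta$, the fast equation is the Langevin dynamics of the $\varphi^4_d$ model on a torus of side $1/\delta$, in the external field $u_\e$. For $d=2,3$ and at low temperature this model has two phases \cite{GJS,FSS}. For $d=3$ and zero field its spectral gap is at most $\exp(-c\,\delta^{-2})$ \cite{CGW}. Thus, if $\delta^2=\e$, the frozen motion need not approach its invariant measure on any bounded interval of slow time. The mixing hypotheses of \cite{Kh,C09} do not hold uniformly in $\e$.

Nevertheless, averaging takes place. Let $p$ be the pressure of the $\varphi^4_d$ model, as a function of the external field, and let $\bar u$ solve
\begin{equation}\label{avintro}
\frac{\partial \bar u}{\partial t}+\partial p(\bar u)\ni\Delta \bar u+B(\bar u)+G(\bar u)\frac{\partial w}{\partial t}.
\end{equation}
We prove that, at every temperature and for every $T>0$,
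\begin{equation}\label{limintro}
\lim_{\e\to0}\ \sup_{t\leq T}\ \E\,|u_\e(t)-\bar u(t)|_{L^2(\mathbb T^d)}=0
\end{equation}
(see Theorem \ref{main} and Corollary \ref{cont}). The averaged reaction is local and has no memory. In the two-phase region the subdifferential $\partial p(0)$ is an interval, and \eqref{avintro} is a free boundary problem. Its solution can stick to the coexistence value $0$. In that case the equation obtained by averaging against the invariant measure of the frozen motion may have no solution at all (see Subsection \ref{ex}).

The substitute for mixing is the following inequality. If $\nu$ is the $\varphi^4_d$ measure on a torus of side $L$, in any external field, and $\ell_0\leq\ell\leq L$, then
\begin{equation}\label{lsiintro}
\int f\log f\,d\nu\leq e^{c\,\ell^d}\int\frac{\|\nabla f\|^2}{f}\,d\nu+c\,\frac{\log\ell}{\ell}\,L^d
\end{equation}
for every probability density $f$ (see Theorem \ref{lsi}). The constants do not depend on the volume, the field or the mesh. Bauerschmidt and Dagallier \cite{BD} proved a logarithmic Sobolev inequality without defect when the susceptibility is bounded. Uniformly in the volume, that condition holds only at high temperature, and in the two-phase region a defect is unavoidable. Inequality \eqref{lsiintro} implies that the free energy per unit volume relaxes in a time independent of the volume. To our knowledge, neither \eqref{lsiintro} nor an averaging principle in the presence of a phase transition was known for these equations.

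\medskip

The proof has four steps. First we observe the field, with Gaussian errors, on a sparse grid of corridors, and we show that this screens the boxes of the grid from one another. Next we show that the observation loses only a bounded factor in the entropy, up to a term proportional to the volume of the corridors. This gives \eqref{lsiintro}. The same device then shows that the pressure in a slowly varying field is local. Finally we freeze the slow variable on short intervals, as Khasminskii did, and compare $u_\e$ with $\bar u$ by convexity.

Several of the tools are borrowed. The principle that boundary terms are negligible in the free energy goes back to Holley \cite{Ho} and to Guo, Papanicolaou and Varadhan \cite{GPV}. Their arguments concern a fixed lattice, and their constants degenerate with the mesh. Gaussian observation is Eldan's stochastic localization, and we use it as Chen and Eldan do \cite{CE}. The idea of combining such a scheme with the inequality of Ding, Song and Sun \cite{DSS} is taken from \cite{BD}. Lemma \ref{SL} is a form of the Simon--Lieb inequality \cite{Li}.

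Our theorem does not contain those of \cite{C09}. We use the gradient structure of the fast equation, its cubic nonlinearity and the linear coupling. Multiplicative noise in the fast equation is not covered.

\section{Assumptions and preliminaries}

Let $H=L^2(\mathbb T^d)$, where $\mathbb T^d=\R^d/\mathbb Z^d$ and $d\leq3$. We write $\langle\cdot,\cdot\rangle_H$ and $|\cdot|_H$ for its scalar product and norm, and $\cL_2(H)$ for the Hilbert--Schmidt operators. Let $\{e_j\}$ be an orthonormal basis of eigenfunctions of $1-\Delta$, with nondecreasing eigenvalues $\alpha_j$, and let $P_N$ be the projection onto the first $N$ of them. We set
\[|z|_*^2:=\sum_j\alpha_j^{-7/4}\langle z,e_j\rangle_H^2,\]
and we note that $\sum_j\alpha_j^{-7/4}<\infty$.

Given positive integers $L$ and $1/a$, let $\La=(a\mathbb Z/L\mathbb Z)^d$, with the distance $|x-y|$ induced by the maximum norm. For functions on $\La$ we write
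\[\int_Af=a^d\sum_{x\in A}f(x),\qquad |A|=\int_A1,\qquad (f,g)=\int_\La fg,\qquad\|f\|^2=(f,f).\]
Gradients and standard Brownian motions in $\R^\La$ refer to this scalar product, and $\Delta_a$ is the nearest neighbour Laplacian. We identify $f\in\R^\La$ with the element of $H$ that equals $f(x)$ on $L^{-1}(x+[0,a)^d)$, so that $\|f\|^2=L^d|f|_H^2$. The orthogonal projection of $H$ onto these step functions is denoted by $\Pi$.

Fix $\la>0$ and $r\in\R$. For $m,h\in\R^\La$ with $m\geq0$, let $\nu_{m,h}$ be the probability measure on $\R^\La$ with density proportional to
\[\exp\left(\frac12(\Delta_a\phi,\phi)-\int_\La\Big[\frac\la4\phi^4+\frac{r+m}2\phi^2-h\phi\Big]\right).\]
We denote its mean by $M_{m,h}(x)$ and its covariance by $C_{m,h}(x,y)$. Kernels act on functions, and are composed, by integration over $\La$. We also set $\nu_h=\nu_{0,h}$, $S_m=C_{m,0}$ and
\[\chi(s)=\int_\La S_s(0,y)\,dy,\qquad F(h)=\log\int e^{(h,\phi)}\,d\nu_0.\]
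Here $s\geq0$ is a constant. The function $F$ is convex, even and nonnegative.

Relative entropy is denoted by $\cR(\mu|\nu)$, and $\Ent_\nu f=\nu(f\log f)-\nu(f)\log\nu(f)$. We shall often use the entropy inequality $\mu(X)\leq\cR(\mu|\nu)+\log\nu(e^X)$.

\medskip

The parameters $L=1/\delta$, $a$, $\la$ and $r$ may all depend on $\e\in(0,1]$, and we assume that $L\to\infty$ as $\e\to0$. The precise form of \eqref{formal} is
\begin{equation}\label{sys}
\left\{\begin{array}{l}
du_\e=\left[\Delta u_\e+B(u_\e)-v_\e\right]dt+G(u_\e)\,dw,\qquad u_\e(0)=u_0,\\[2mm]
\displaystyle dv_\e=\frac1\e\left[\Delta_av_\e-\la v_\e^3-rv_\e+\Pi u_\e\right]dt+\sqrt{2/\e}\;dW.
\end{array}\right.
\end{equation}
Here $w$ is a cylindrical Wiener process in $H$ and $W$ is an independent standard Brownian motion in $\R^\La$, both relative to a filtration $\{\mathcal F_t\}$. In the next hypotheses $c_0,s_0\geq1$ do not depend on $\e$.

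\begin{Hypothesis}\label{H1}
The mappings $B:H\to H$ and $G:H\to\cL_2(H)$ are Lipschitz continuous and $u_0\in H$. The datum $v_\e(0)$ is $\mathcal F_0$-measurable and $\cR(\cL(v_\e(0))|\nu_0)\leq c_0L^d$.
\end{Hypothesis}

\begin{Hypothesis}\label{H2}
It holds
\begin{equation}\label{h2}
M_{0,1}\leq c_0,\qquad\int_{s_0}^\infty\Big(\chi(s)-\frac1s\Big)^+ds\leq c_0.
\end{equation}
\end{Hypothesis}

\begin{Hypothesis}\label{H3}
For every constant field $z\in\R$, the pressure $p_\e(z):=L^{-d}F(z)$ converges to a limit $p(z)$ as $\e\to0$.
\end{Hypothesis}

For fixed $\e$ the fast equation is finite dimensional and its drift is locally Lipschitz and coercive. Hence \eqref{sys} has a unique solution, with locally bounded second moments.

\begin{Remark}\label{rem}
Hypothesis \ref{H2} expresses only the stability of the model. It does not restrict the temperature.
\begin{enumerate}
\item Let $\la$ and $r$ be fixed and $a$ arbitrary. This covers lattice equations and, for $d=1$, the continuum limit. The Brascamp--Lieb inequality gives $\chi(s)\leq(s+r)^{-1}$ for $s>-r$. An integration by parts gives $\la\,\nu_1(\phi(0)^3)+rM_{0,1}=1$, and $\nu_1(\phi(0)^3)\geq M_{0,1}^3$ by the Griffiths inequality. Both bounds in \eqref{h2} follow.

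\item Let $d=2,3$, fix $\la>0$ and $r_0\in\R$, and take the renormalized value
\begin{equation}\label{ren}
r=r_0-3\la\,\mathsf G_a(0)+6\la^2\int_\La\mathsf G_a^3,
\end{equation}
where $\mathsf G_a$ is the Green function of $1-\Delta_a$. The second bound in \eqref{h2} is the small scale susceptibility estimate of \cite[Section 3]{BD}, written in the variable $s=1/t$. It is uniform in $a$ and $L$. For the first bound we use the classical convergence and stability theorems for $\varphi^4_d$ (\cite{GRS} for $d=2$, and \cite{Pa,SS,BG} for $d=3$). For fixed $L$, the function $z\mapsto L^{-d}F(z)$ converges as $a\to0$, and the limit $p^L$ is locally bounded, uniformly in $L$. By convexity $M_{0,1}\leq L^{-d}F(2)$. Thus Hypothesis \ref{H2} holds for \emph{all} $\la$ and $r_0$, as soon as $a\leq a_0(L)$.

\item Hypothesis \ref{H3} is the existence of the thermodynamic limit. By \eqref{Fb} below and convexity, it always holds along subsequences.

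\item Since $\cR(\nu_h|\nu_0)\leq F(2h)$, by \eqref{Fb} the fast field may be started from the Gibbs measure in any bounded field. In particular it may start in the wrong phase.
\end{enumerate}
\end{Remark}

Until the end of Section \ref{secav}, we denote by $c$ positive constants that depend only on $d$, $c_0$ and $s_0$.

\subsection{Correlation inequalities}

We use four known inequalities. The last three pass from Ising ferromagnets to $\nu_{m,h}$ by the approximation theorem of Simon and Griffiths \cite{SG}; see also \cite{BD}.
\begin{description}
\item[(FKG)] If the logarithm of a density has nonnegative mixed second derivatives, increasing functions are nonnegatively correlated. In particular $C_{m,h}\geq0$, and $M_{m,h}$ increases with $h$.
\item[(G)] If $h\geq0$, monomials in $\phi$ have nonnegative means and covariances under $\nu_{m,h}$. In particular $S_m$ and $M_{m,h}$ decrease with $m$.
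\item[(GHS)] On the set $h\geq0$, the kernel $C_{m,h}$ decreases with $h$.
\item[(DSS)] For every $g$ and every $k\geq0$, we have $M_{m,g+k}-M_{m,g-k}\leq2M_{m,k}$ \cite[Theorem 1.1]{DSS}. Letting $k\to0$, we get $C_{m,g}\leq S_m$.
\end{description}
All these inequalities are pointwise. We define
\[\Phi_{m,g}(k):=\log\int e^{(k,\phi-M_{m,g})}\,d\nu_{m,g}=\int_0^1(k,M_{m,g+tk}-M_{m,g})\,dt.\]

\begin{Lemma}\label{resp}
Under Hypothesis \ref{H2}, for all $m\geq0$ and $g,k\in\R^\La$,
\begin{equation}\label{sup}
\max|M_{m,g+k}-M_{m,g}|\leq c_0\,(2+\max|k|)
\end{equation}
and
\begin{equation}\label{lap}
\Phi_{m,g}(k)\leq2c_0\int_\La|k|+\frac{c_0}2\|k\|^2\leq c_0\left(2\,|\mathrm{supp}\,k|+\|k\|^2\right).
\end{equation}
Moreover, if $A$ is contained in a cube of side $2\ell$, with $\ell\geq1$, then
\begin{equation}\label{box}
\int_AS_m(x,y)\,dy\leq c\,\ell^d,\qquad x\in\La.
\end{equation}
\end{Lemma}

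\begin{proof}
By (FKG) and (DSS), the latter centred at $g\pm|k|/2$, and then by (G) and (GHS),
\[|M_{m,g+k}-M_{m,g}|\leq2M_{m,|k|/2}\leq2M_{0,1+|k|/2}\leq2c_0+C_{0,1}|k|.\]
The row integrals of $C_{0,1}$ equal the derivative at $z=1$ of $z\mapsto M_{0,z}$. This function is concave on $[0,\infty)$ and vanishes at $0$, so the derivative is at most $c_0$. This gives \eqref{sup}. As $C_{0,1}$ is symmetric and nonnegative, its operator norm is at most $c_0$, and \eqref{lap} follows.

If $|E|\geq1$, apply \eqref{lap} with $m=g=0$ and $k=\pm1_E/|E|$. We get $\nu_0((1_E,\phi)^2)\leq c|E|^2$. Hence $\int_E\int_{E'}S_0\leq c|E||E'|$ whenever $|E|,|E'|\geq1$. Let $U=\La\cap[0,1)^d$. By (G) and translation invariance,
\[\int_AS_m(x,y)\,dy\leq\int_U\int_AS_0(x+z,y+z)\,dy\,dz\leq\int_{x+U}\int_{A+U}S_0\leq c\,\ell^d.\qedhere\]
\end{proof}

In particular, since $M_{0,0}=0$,
\begin{equation}\label{Fb}
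0\leq F(h)\leq c_0\left(2L^d+\|h\|^2\right).
\end{equation}

\subsection{Gaussian observation}

Let $\phi$ have law $\nu=\nu_{m,h}$, let $\beta$ be an independent standard Brownian motion and let $A\subset\La$. The \emph{observation of $\nu$ on $A$} is the process $Y_s=1_A(s\phi+\beta_s)$. By Bayes' formula, the law of $\phi$ given the observation up to time $s$ is
\[\nu^s:=\nu_{m+s1_A,\,h+Y_s}.\]
In particular $\E\,\nu^s=\nu$. By the innovation theorem,
\begin{equation}\label{inn}
dY_s=1_A\big(M_{m+s1_A,\,h+Y_s}\,ds+d\tilde\beta_s\big),\qquad Y_0=0,
\end{equation}
for another standard Brownian motion $\tilde\beta$. Due to (DSS), the drift is Lipschitz continuous in $Y_s$.

\begin{Lemma}\label{SL}
If $K>0$ and $m'=m+K1_A$, then
\[S_m\leq S_{m'}+K\,S_{m'}1_AS_m,\qquad S_m\leq S_{m'}+K\,S_m1_AS_{m'}.\]
\end{Lemma}

\begin{proof}
Observe $\nu_{m,0}$ on $A$ and set $Y=Y_K$. Then
\[S_m(x,y)=\E\,C_{m',Y}(x,y)+\E\big[M_{m',Y}(x)\phi(y)\big],\]
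and the first term is at most $S_{m'}(x,y)$. By (DSS), the odd function $Y\mapsto(S_{m'}Y)(x)-M_{m',Y}(x)$ is increasing. The joint density of $(\phi,Y)$ is even and satisfies the condition in (FKG). Therefore
\[\E\big[M_{m',Y}(x)\phi(y)\big]\leq\E\big[(S_{m'}Y)(x)\phi(y)\big]=K\,(S_{m'}1_AS_m)(x,y).\]
The second inequality is the transpose of the first.
\end{proof}

The next lemma is the entropic stability argument of \cite{CE}, with a defect added.

\begin{Lemma}\label{loc}
Let $\alpha(\cdot)>0$ be bounded and measurable and let $\kappa\geq0$. Assume that
\[\Phi_{m+s1_A,\,g}(k)\leq\tfrac12\alpha(s)\|k\|^2+\kappa\]
for all $s\leq t$, all $g$ and all $k$ supported in $A$. If $f$ is bounded above and away from zero, then
\[\Ent_\nu f\leq\exp\Big(\int_0^t\alpha(s)\,ds\Big)\big(\E\,\Ent_{\nu^t}f+\kappa\,\nu(f)\big).\]
\end{Lemma}

\begin{proof}
Set $f_s=\nu^s(f)$ and $\mu^s=f\nu^s/f_s$. Let $b_s$ be the restriction to $A$ of the difference between the means of $\mu^s$ and $\nu^s$. The martingale $f_s$ satisfies $df_s=f_s\,(b_s,d\tilde\beta_s)$. Hence
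\[e(s):=\E\,\Ent_{\nu^s}f=\nu(f\log f)-\E[f_s\log f_s]\]
satisfies $-e'(s)=\frac12\E[f_s\|b_s\|^2]$. The entropy inequality with $k=b_s/\alpha(s)$ gives $\frac12\|b_s\|^2\leq\alpha(s)(\cR(\mu^s|\nu^s)+\kappa)$. Since $f_s\cR(\mu^s|\nu^s)=\Ent_{\nu^s}f$, we obtain $-e'\leq\alpha\,(e+\kappa\nu(f))$, and it remains to integrate.
\end{proof}

\section{The fast motion equation}

Throughout this section we assume Hypothesis \ref{H2}. We first show that a mass placed on a sparse grid destroys long range order. We then deduce \eqref{lsiintro} and a relaxation estimate for the fast motion.

\subsection{Screening}

\begin{Lemma}\label{decay}
There is $K\geq1$, depending only on $c_0$ and $s_0$, such that
\[\int_\La e^{|x|}S_K(0,x)\,dx\leq c.\]
\end{Lemma}

\begin{proof}
Let $\omega(x)=\min_{n\in\mathbb Z}\cosh(x_1+nL)$. Then
\[\Delta_a\omega\leq2\omega,\qquad\omega(x+y)+\omega(x-y)\leq2\,\omega(x)\omega(y).\]
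Set $Z(s)=\int_\La(\omega(x)-1)S_s(0,x)\,dx$. Lemma \ref{SL} with $A=\La$ gives, in the limit of a small increment of mass, $-\partial_sS_s\leq S_sS_s$. As $\omega\geq1$ and $S_s(0,\cdot)$ is even,
\begin{equation}\label{ric}
-Z'\leq(\chi+Z)^2-\chi^2=Z\,(2\chi+Z).
\end{equation}

Next we look at large $s$, for a fixed lattice. Integration by parts and (G) give, for $x\neq0$,
\[(s+r-\Delta_a)S_s(0,\cdot)(x)=-\la\,\nu_{s,0}\big(\phi(x)^3\phi(0)\big)\leq0.\]
Multiplying by $\omega-1$, which vanishes at $0$, we get $(s+r)Z\leq2(\chi+Z)$. Since $\chi(s)\leq(s+r)^{-1}$ for $s>-r$, the function $V(s)=s^2Z(s)$ satisfies $\limsup_{s\to\infty}V(s)\leq2$.

By \eqref{ric}, $-V'\leq V\,[2(\chi-1/s)+V/s^2]$. Let $c_1=4e^{2c_0}$ and $K=2\max(s_0,c_1)$. If $s\geq K$ and $V\leq c_1$ on $[s,\infty)$, then \eqref{h2} gives
\[V(s)\leq2\exp(2c_0+c_1/K)<c_1.\]
By continuity, $V(K)\leq c_1$. Moreover $\chi$ is decreasing, so that $\chi(K)\leq(K-s_0)^{-1}\int_{s_0}^K\chi\leq c$. Thus $\int\omega\,S_K(0,\cdot)\leq c$. The same holds for each coordinate, and the lemma follows.
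\end{proof}

From now on $K$ is this constant. Given an integer $\ell\leq L$, we partition $\La$ into a grid of boxes $Q$ whose sides are integers between $\ell$ and $2\ell$. The \emph{core} $Q^\circ$ is the set of points of $Q$ at distance greater than
\[\varrho:=(3d+1)\log\ell\]
from its faces. The set of \emph{corridors} is $\Gamma=\La\setminus\bigcup_QQ^\circ$. Clearly
\begin{equation}\label{thin}
|Q\setminus Q^\circ|\leq c\,\frac{\log\ell}\ell\,|Q|,\qquad|\Gamma|\leq c\,\frac{\log\ell}\ell\,L^d.
\end{equation}

\begin{Lemma}\label{screen}
There is $\ell_0$, depending only on $d$, $c_0$ and $s_0$, such that for $\ell_0\leq\ell\leq L$ the kernel $S:=S_{K1_\Gamma}$ satisfies
\[\max_{x\in\La}\int_\La S(x,y)\,dy\leq c\,\ell^d,\qquad\int_{Q^\circ}\int_{\La\setminus Q}S(x,y)\,dy\,dx\leq1\quad\text{for every }Q.\]
\end{Lemma}

\begin{proof}
Let $S^Q$ be the kernel $S_m$ with $m=K$ outside $Q^\circ$ and $m=0$ on $Q^\circ$. By Lemma \ref{SL}, $S^Q\leq S_K+KS^Q1_{Q^\circ}S_K$. Together with \eqref{box} and Lemma \ref{decay}, this gives, for $x\in Q^\circ$,
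\begin{equation}\label{one}
\int_\La S^Q(x,y)\,dy\leq c\,\ell^d,\qquad\int_{\La\setminus Q}S^Q(x,y)\,dy\leq c\,\ell^de^{-\varrho}.
\end{equation}
Let $A\subset\La\setminus Q$ be the union of all the other cores. By Lemma \ref{SL} again,
\begin{equation}\label{two}
S\leq S^Q+K\,S^Q1_AS.
\end{equation}
Let $X$ be the maximum of $\int_\La S(x,y)\,dy$ over $x\notin\Gamma$, which is finite. From \eqref{one} and \eqref{two} we get $X\leq c\ell^d+c\ell^de^{-\varrho}X$. Hence $X\leq c\ell^d$ if $\ell$ is large.

For arbitrary $x$, the first assertion now follows from $S\leq S_K+KS_K1_{\La\setminus\Gamma}S$. Finally, \eqref{one} and \eqref{two} bound the double integral by
\[|Q|\,c\,\ell^de^{-\varrho}(1+KX)\leq c\,\ell^{3d}e^{-\varrho}=c/\ell.\qedhere\]
\end{proof}

\subsection{A logarithmic Sobolev inequality with small defect}

\begin{Theorem}\label{lsi}
Under Hypothesis \ref{H2}, for every $\ell_0\leq\ell\leq L$, every $h\in\R^\La$ and every smooth $f>0$,
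\[\Ent_{\nu_h}f\leq A_\ell\int\frac{\|\nabla f\|^2}{f}\,d\nu_h+\kappa_\ell\,L^d\int f\,d\nu_h,\]
where $A_\ell=e^{c\,\ell^d}$ and $\kappa_\ell=c\,\ell^{-1}\log\ell$.
\end{Theorem}

\begin{proof}
By truncation we may assume that $f$ is bounded above and away from zero.

{\em Step 1.} Let $\nu=\nu_{K1_\Gamma,\,g}$, with $g$ arbitrary, and observe $\nu$ on the whole of $\La$. By (FKG), (DSS) and (G), for every field $g'$ we have
\[0\leq C_{K1_\Gamma+s,\,g'}\leq\min(S,S_s).\]
By Lemma \ref{screen}, the operator norm of this covariance is at most $\alpha(s):=\min(c\ell^d,\chi(s))$. So Lemma \ref{loc} applies with this $\alpha$ and with $\kappa=0$. For $t>s_0$, Hypothesis \ref{H2} gives
\[\int_0^t\alpha(s)\,ds\leq c\,s_0\ell^d+\log(t/s_0)+c_0.\]
If also $t>-r$, the measure $\nu^t$ is $(t+r)$-strongly log-concave. The Bakry--\'Emery criterion and the identity $\E\,\nu^t=\nu$ yield
\[\E\,\Ent_{\nu^t}f\leq\frac1{2(t+r)}\int\frac{\|\nabla f\|^2}f\,d\nu.\]
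We multiply the two bounds and let $t\to\infty$. Since $t/(t+r)\to1$, the constant $r$ disappears, and
\begin{equation}\label{pinned}
\Ent_\nu f\leq e^{c\,\ell^d}\int\frac{\|\nabla f\|^2}f\,d\nu.
\end{equation}

{\em Step 2.} Now observe $\nu_h$ on $\Gamma$ up to time $K$. By \eqref{lap}, Lemma \ref{loc} applies with $\alpha=2c_0$ and $\kappa=2c_0|\Gamma|$. Thus
\[\Ent_{\nu_h}f\leq e^{2c_0K}\left(\E\,\Ent_{\nu_{K1_\Gamma,\,h+Y_K}}f+2c_0|\Gamma|\,\nu_h(f)\right).\]
We apply \eqref{pinned} inside the expectation and recall that $\E\,\nu_{K1_\Gamma,\,h+Y_K}=\nu_h$. Since $K$ does not depend on $\ell$, the conclusion follows from \eqref{thin}.
\end{proof}

\begin{Proposition}\label{relax}
Let $\ell_0\leq\ell\leq L$ and $h\in\R^\La$. Let $\theta$ be progressively measurable and square integrable, and let $v$ solve, on $[s,t]$,
\[dv=\frac1\e\left[\Delta_av-\la v^3-rv+h+\theta\right]d\sigma+\sqrt{2/\e}\;dW.\]
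Set $\tau=(t-s)/\e$ and $q=1+e^{\tau/A_\ell}$. Then
\[\cR(\cL(v(t))|\nu_h)\leq\frac2q\,\cR(\cL(v(s))|\nu_h)+\kappa_\ell L^d+\frac1{2\e}\int_s^t\E\|\theta(\sigma)\|^2\,d\sigma.\]
\end{Proposition}

\begin{proof}
Let $P^h_\tau$ be the transition semigroup of the equation with $\e=1$ and $\theta=0$. It is symmetric in $L^2(\nu_h)$, with Dirichlet form $\int\|\nabla f\|^2d\nu_h$. By Theorem \ref{lsi} and Gross's theorem in its defective form \cite[Section 5.2]{BGL}, the norm of $P^h_\tau$ from $L^2(\nu_h)$ to $L^q(\nu_h)$ is at most $\exp(\kappa_\ell L^d/2)$.

Let $f$ be bounded and measurable, with $\nu_h(e^f)=1$. By the Girsanov theorem and the entropy inequality, applied conditionally on $\mathcal F_s$,
\[\frac12\,\E f(v(t))\leq\E\log\big(P^h_\tau e^{f/2}\big)(v(s))+\frac1{4\e}\int_s^t\E\|\theta(\sigma)\|^2\,d\sigma.\]
By the entropy inequality once more, the first term on the right is at most
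\[\frac1q\,\cR(\cL(v(s))|\nu_h)+\log\big\|P^h_\tau e^{f/2}\big\|_{L^q(\nu_h)}\leq\frac1q\,\cR(\cL(v(s))|\nu_h)+\frac{\kappa_\ell L^d}2.\]
Taking the supremum over $f$ concludes the proof.
\end{proof}

\begin{Remark}
Take $\theta=0$ and $\ell$ a small multiple of $(\log\tau)^{1/d}$, and assume that $L\geq\ell$. If the initial relative entropy is of order $L^d$, then after a large time $\tau$ the relative entropy per unit volume of the $\varphi^4_d$ dynamics is $O\big((\log\tau)^{-1/d}\log\log\tau\big)$. This holds at any temperature and in any field, uniformly in $L$ and $a$.
\end{Remark}

\section{The averaged equation}\label{secav}

\subsection{The averaged reaction coefficient}

For $h\in H$ we define
\[\cP_\e(h)=L^{-d}F(\Pi h),\qquad\cP(h)=\int_{\mathbb T^d}p(h(\xi))\,d\xi.\]
By \eqref{Fb}, both functionals are convex and take values between $0$ and $c(1+|h|_H^2)$. Therefore
\begin{equation}\label{lip}
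|\cP(h)-\cP(h')|\leq c\,(1+|h|_H+|h'|_H)\,|h-h'|_H,
\end{equation}
and the same holds for $\cP_\e$. Our aim is to show that $\cP_\e\to\cP$. The main point is that the mean of the field in a box is essentially determined by the external field in that box. Notice that $M_{0,z}=p'_\e(z)$ for a constant field $z$.

\begin{Lemma}\label{local}
Assume Hypothesis \ref{H2} and let $\ell_0\leq\ell\leq L$, $\eta\in(0,1]$ and $\max|h|\leq b$. Then, for every box $Q$,
\[p'_\e\big(\min_Qh-\eta\big)-R\leq\frac1{|Q|}\int_QM_{0,h}\leq p'_\e\big(\max_Qh+\eta\big)+R,\]
where $R=c\,(1+b)\log\ell/(\eta\,\ell)$.
\end{Lemma}

\begin{proof}
By symmetry it is enough to prove the upper bound. Let $h'$ be the constant field $\max_Qh+\eta$. Let $Y$ and $Y'$ be the observations of $\nu_h$ and $\nu_{h'}$ on $\Gamma$, constructed by solving \eqref{inn} with the same $\tilde\beta$. By \eqref{sup} and the Gronwall lemma, the fields $g=h+Y_K$ and $g'=h'+Y'_K$ satisfy
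\[\max|g-g'|\leq c\,(1+b).\]
Moreover, $g\leq g'-\eta$ on $Q^\circ$.

Write $\tilde M_g=M_{K1_\Gamma,\,g}$, and let $\tilde F(g)$ be the logarithm of the corresponding partition function, so that $\nabla\tilde F=\tilde M$. Set $k=(g-g')1_{\La\setminus Q^\circ}$ and
\[\psi(t)=\tilde F(g'+tk)-\tilde F(g'+tk-\eta1_{Q^\circ})=\int_0^\eta\int_{Q^\circ}\tilde M_{g'+tk-\sigma1_{Q^\circ}}\,d\sigma.\]
Since $g\leq g'+k-\eta1_{Q^\circ}$, (FKG) gives
\[\eta\int_{Q^\circ}\tilde M_g\leq\psi(1),\qquad\psi(0)\leq\eta\int_{Q^\circ}\tilde M_{g'}.\]
On the other hand, $\psi'(t)=(k,D_t)$, where $D_t=\tilde M_{g'+tk}-\tilde M_{g'+tk-\eta1_{Q^\circ}}\geq0$. On $Q\setminus Q^\circ$ we use $D_t\leq3c_0$, which follows from \eqref{sup}. Outside $Q$ we use $D_t\leq\eta\,S1_{Q^\circ}$, which follows from (DSS). By Lemma \ref{screen},
\[|\psi'(t)|\leq c\,(1+b)\left(|Q\setminus Q^\circ|+1\right).\]
Now we take expectations. As $\E\tilde M_g=M_{0,h}$ and $\E\tilde M_{g'}=p'_\e(h')$, we obtain
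\[\int_{Q^\circ}M_{0,h}\leq|Q^\circ|\,p'_\e(h')+\frac{c\,(1+b)}\eta\left(|Q\setminus Q^\circ|+1\right).\]
By \eqref{sup}, both $|M_{0,h}|$ and $|p'_\e(h')|$ are at most $c(1+b)$. Thus the claim follows from \eqref{thin}.
\end{proof}

\begin{Proposition}\label{press}
Under Hypotheses \ref{H2} and \ref{H3}, $\cP_\e(h)\to\cP(h)$ for every $h\in H$.
\end{Proposition}

\begin{proof}
In view of \eqref{lip} we may assume that $h$ is continuous. Fix $\eta\in(0,1]$ and $\ell\geq\ell_0$, and let $h_Q$ be a value of $h$ on the image of $Q$ in $\mathbb T^d$. For small $\e$ we have $|\Pi h-h_Q|\leq\eta$ on every $Q$. Hence
\[\cP_\e(h)=L^{-d}\int_0^1(\Pi h,M_{0,t\Pi h})\,dt=L^{-d}\sum_Q\int_0^1h_Q\int_QM_{0,t\Pi h}\,dt+O(\eta),\]
with constants depending on $\max|h|$. By Lemma \ref{local}, the average of $M_{0,t\Pi h}$ over $Q$ lies between $p'_\e(th_Q-2\eta)-R$ and $p'_\e(th_Q+2\eta)+R$. Furthermore,
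\[\int_0^1h_Q\,p'_\e(th_Q\pm2\eta)\,dt=p_\e(h_Q\pm2\eta)-p_\e(\pm2\eta)=p_\e(h_Q)+O(\eta).\]
Therefore $\cP_\e(h)=L^{-d}\sum_Q|Q|\,p_\e(h_Q)+O(\eta+R)$. The convex functions $p_\e$ converge to $p$ locally uniformly. We conclude by letting $\e\to0$, then $\ell\to\infty$ and finally $\eta\to0$.
\end{proof}

\subsection{Solutions of the averaged equation}

A solution of the averaged equation on $[0,T]$ is a pair of progressively measurable processes $\bar u\in L^2(\Omega;C([0,T];H))$ and $\bar v\in L^2(\Omega\times(0,T);H)$ such that, in the mild sense,
\begin{equation}\label{av}
\begin{array}{l}
d\bar u=\left[\Delta\bar u+B(\bar u)-\bar v\right]dt+G(\bar u)\,dw,\qquad\bar u(0)=u_0,\\[2mm]
\bar v(t,\xi)\in\partial p(\bar u(t,\xi))\quad\text{almost everywhere.}
\end{array}
\end{equation}
The graph $\partial p$ is maximal monotone and has linear growth, so there is a unique solution (see \cite{BR}). We recall the reason. The Yosida approximations $\beta_n$ of $\partial p$ satisfy
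\[(\beta_n(z)-\beta_{n'}(z'))(z-z')\geq-c\,(1/n+1/n')(1+z^2+z'^2).\]
By It\^o's formula, the corresponding solutions $u^n$ are Cauchy in $L^2(\Omega;C([0,T];H))$, and a weak limit of $\beta_n(u^n)$ provides $\bar v$. Uniqueness follows from monotonicity.

\section{A priori bounds for the solution of system \eqref{sys}}

From now on we fix $T>0$ and assume that $L\geq\ell_0$. Constants may also depend on $T$, $B$, $G$ and $u_0$, but not on $\e$, $L$, $a$, $\la$ or $r$.

\begin{Proposition}\label{apriori}
Under Hypotheses \ref{H1} and \ref{H2}, for all $t\leq T$,
\begin{equation}\label{ap1}
\E|u_\e(t)|_H^2+\E|v_\e(t)|_*^2+L^{-d}\,\cR(\cL(v_\e(t))|\nu_0)\leq c.
\end{equation}
Moreover, there are constants $c_N$ and $\rho_N$, with $\rho_N\to0$, such that for all $s,t\leq T$
\begin{equation}\label{ap2}
\E|u_\e(t)-P_Nu_\e(t)|_H^2\leq\rho_N^2,\qquad\E|P_N(u_\e(t)-u_\e(s))|_H^2\leq c_N|t-s|,
\end{equation}
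and $\E\sup_{t\leq T}|P_Nu_\e(t)|_H^2\leq c_N$.
\end{Proposition}

\begin{proof}
Set $\gamma(t)=\sup_{s\leq t}\E|u_\e(s)|_H^2$. We use Proposition \ref{relax} with $\ell=\ell_0$, $h=0$ and $\theta=\Pi u_\e$. Choose $\tau$ such that $2/q\leq1/2$. We iterate the estimate over consecutive intervals of length $\e\tau$. On the last, shorter interval we use only $2/q\leq1$. This gives
\begin{equation}\label{entb}
\cR(\cL(v_\e(t))|\nu_0)\leq c\,L^d\,(1+\gamma(t)).
\end{equation}

Let $X=\langle\phi,e_j\rangle_H$. By \eqref{Fb}, $\nu_0(e^{zL^dX})\leq\exp(c_0L^d(2+z^2))$ for all $z\in\R$. We integrate this inequality in $z$ against the centred Gaussian law with variance $(4c_0L^d)^{-1}$, and find
\[\nu_0\big(\exp(L^dX^2/8c_0)\big)\leq\sqrt2\,e^{2c_0L^d}.\]
By the entropy inequality and \eqref{entb}, $\E\langle v_\e(t),e_j\rangle_H^2\leq c(1+\gamma(t))$, uniformly in $j$. Summing with the weights $\alpha_j^{-7/4}$, we get
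\begin{equation}\label{vb}
\E|v_\e(t)|_*^2\leq c\,(1+\gamma(t)).
\end{equation}

For $t\leq T$ and $N\geq0$ we have
\begin{equation}\label{smooth}
|(1-P_N)e^{t\Delta}z|_H\leq c\,t^{-7/8}e^{-\alpha_{N+1}t/2}\,|z|_*.
\end{equation}
The mild form of the slow equation, with \eqref{vb} and \eqref{smooth} for $N=0$, gives
\[\gamma(t)\leq c+c\int_0^t(t-s)^{-7/8}\gamma(s)\,ds.\]
The singular Gronwall lemma yields $\gamma(T)\leq c$, and \eqref{ap1} follows. Applying $1-P_N$ to the mild form, we obtain the first bound in \eqref{ap2}, with
\[\rho_N^2=c\,|u_0-P_Nu_0|_H^2+c\Big(\int_0^Ts^{-7/8}e^{-\alpha_{N+1}s/2}\,ds\Big)^2+\frac c{\alpha_{N+1}}.\]
Finally, $P_Nu_\e$ is a finite dimensional It\^o process whose coefficients have second moments at most $c_N$. This gives the remaining two bounds.
\end{proof}

\section{The key lemma}

For $u,v,k\in H$ we define
\[\Theta(u,v;k)=\big(\langle v,k\rangle_H-\cP(u+k)+\cP(u)\big)^+.\]
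Thus $v\in\partial p(u)$ almost everywhere if and only if $\Theta(u,v;k)=0$ for all $k$.

\begin{Lemma}\label{key}
Assume Hypotheses \ref{H1}--\ref{H3}. Then, for every $t\in(0,T]$ and every smooth $k$,
\[\lim_{\e\to0}\E\,\Theta(u_\e(t),v_\e(t);k)=0.\]
\end{Lemma}

\begin{proof}
Fix $\eta\in(0,1)$. Choose $\ell$ such that $\kappa_\ell\leq\eta$, and then $\tau\geq1$ such that $2/(1+e^{\tau/A_\ell})\leq\eta$. Let $\e$ be so small that $L\geq\ell$ and $s:=t-\e\tau>0$. Below, $c$ may depend on $k$ but not on $\eta$.

{\em Step 1.} We freeze the slow variable at one of finitely many values. Choose $N$ with $\rho_N^2\leq\eta/\tau$, and a $\sqrt{\eta/\tau}$-net $h_1,\dots,h_n$ of the ball of radius $\eta^{-1/2}$ in $P_NH$. These choices do not depend on $\e$. If $|u_\e(s)|_H\leq\eta^{-1/2}$, let $J$ be the index of the first point of the net closest to $P_Nu_\e(s)$. Otherwise let $J=0$. By Proposition \ref{apriori}, for small $\e$ and all $\sigma\in[s,t]$,
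\begin{equation}\label{net}
\mathbb P(J=0)\leq c\,\eta,\qquad\E\big[|u_\e(\sigma)-h_J|_H^2;\,J\neq0\big]\leq9\eta/\tau.
\end{equation}
In particular, $\E[|h_J|_H^2;\,J\neq0]\leq c$.

{\em Step 2.} We show that the fast field is close to the frozen Gibbs measure, in entropy per unit volume. Let $\pi_j=\mathbb P(J=j)$, and let $\mu^j_\sigma$ be the law of $v_\e(\sigma)$ given $J=j$. Since $J$ takes at most $n+1$ values, \eqref{ap1} gives
\[\sum_j\pi_j\,\cR(\mu^j_s|\nu_0)\leq\cR(\cL(v_\e(s))|\nu_0)+\log(n+1)\leq c\,L^d+\log(n+1).\]
For all $\mu$ and $h$, the entropy inequality gives
\[\cR(\mu|\nu_h)=\cR(\mu|\nu_0)-\int(h,\phi)\,d\mu+F(h)\leq2\,\cR(\mu|\nu_0)+2F(h).\]
Hence, by \eqref{Fb},
\[\sum_{j\geq1}\pi_j\,\cR(\mu^j_s|\nu_{\Pi h_j})\leq c\,L^d+2\log(n+1).\]
As $J$ is $\mathcal F_s$-measurable, we can apply Proposition \ref{relax} under $\mathbb P(\,\cdot\,|J=j)$, with $h=\Pi h_j$ and $\theta=\Pi(u_\e-h_j)$. Summing over $j$ and using \eqref{net}, we obtain
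\begin{equation}\label{small}
\sum_{j\geq1}\pi_j\,\cR(\mu^j_t|\nu_{\Pi h_j})\leq c\,\eta\,L^d+2\log(n+1).
\end{equation}

{\em Step 3.} The function
\[X_j(\phi)=L^d\big(\langle\phi,k\rangle_H-\cP_\e(h_j+k)+\cP_\e(h_j)\big)\]
satisfies $\nu_{\Pi h_j}(e^{X_j})=1$. Since $e^{X^+}\leq1+e^X$, the entropy inequality gives
\[\mu^j_t(X_j^+)\leq\cR(\mu^j_t|\nu_{\Pi h_j})+\log2.\]
We multiply by $\pi_jL^{-d}$, sum over $j\geq1$ and let $\e\to0$, so that $L\to\infty$. By \eqref{small} and Proposition \ref{press}, used at finitely many points,
\[\limsup_{\e\to0}\,\E\big[\Theta(h_J,v_\e(t);k);\,J\neq0\big]\leq c\,\eta.\]
By \eqref{lip} and \eqref{net}, replacing $h_J$ with $u_\e(t)$ costs at most $c\sqrt\eta$. Moreover $\Theta(u,v;k)\leq c(1+|u|_H+|v|_*)$. So, by \eqref{ap1} and \eqref{net}, the event $\{J=0\}$ also contributes at most $c\sqrt\eta$. As $\eta$ is arbitrary, the lemma is proved.
\end{proof}

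\section{The averaging limit}

\begin{Theorem}\label{main}
Assume Hypotheses \ref{H1}--\ref{H3}, and let $L\to\infty$ at any speed as $\e\to0$. Let $(\bar u,\bar v)$ be the solution of the averaged equation \eqref{av}. Then, for every $T>0$,
\begin{equation}\label{lim}
\lim_{\e\to0}\ \sup_{t\leq T}\ \E\,|u_\e(t)-\bar u(t)|_H=0.
\end{equation}
Moreover, $u_\e\to\bar u$ in probability in $L^2(0,T;H)$. For every smooth $k$ and every $t\leq T$,
\begin{equation}\label{limv}
\int_0^t\langle v_\e(s)-\bar v(s),k\rangle_H\,ds\to0\quad\text{in probability.}
\end{equation}
\end{Theorem}

\begin{proof}
Set $y=u_\e-\bar u$, $y_N=P_Ny$ and $\Psi_N=\log(1+|y_N|_H^2)$. As $\bar u\in L^2(\Omega;C([0,T];H))$, after enlarging $\rho_N$ we may assume that $\E|y(t)-y_N(t)|_H^2\leq\rho_N^2$ for all $t$ and $\e$, with $\rho_N\to0$.

We apply It\^o's formula to $\Psi_N$ and drop the nonpositive terms. The Lipschitz continuity of $B$ and $G$ and the inequality $z/(1+z)\leq\log(1+z)$ give
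\begin{equation}\label{ito}
\E\Psi_N(t)\leq c\int_0^t\E\Psi_N(s)\,ds+c\,\rho_N^2+2\int_0^t\E\,\frac{\langle\bar v-v_\e,y_N\rangle_H}{1+|y_N|_H^2}\,ds.
\end{equation}
By the definition of $\Theta$, and because $\bar v\in\partial p(\bar u)$,
\begin{align*}
-\langle v_\e,y_N\rangle_H&\leq\cP(u_\e-y_N)-\cP(u_\e)+\Theta(u_\e,v_\e;-y_N),\\
\langle\bar v,y_N\rangle_H&\leq\cP(\bar u+y_N)-\cP(\bar u).
\end{align*}
Now $u_\e-y_N=\bar u+(y-y_N)$ and $\bar u+y_N=u_\e-(y-y_N)$. So, adding the two lines and using \eqref{lip}, we get
\begin{equation}\label{mono}
\langle\bar v-v_\e,y_N\rangle_H\leq\Theta(u_\e,v_\e;-y_N)+c\,(1+|u_\e|_H+|\bar u|_H)\,|y-y_N|_H.
\end{equation}
The last term has expectation at most $c\,\rho_N$.

We claim that, for fixed $N$,
\begin{equation}\label{rem0}
\lim_{\e\to0}\int_0^T\E\,\frac{\Theta(u_\e,v_\e;-y_N)}{1+|y_N|_H^2}\,ds=0.
\end{equation}
The quotient is at most $c_N(1+|u_\e|_H+|v_\e|_*)$, which is bounded in $L^2(\Omega)$. Hence the event $\{|y_N|_H>b\}$ contributes at most $c_N/b$. On the ball of radius $b$ in $P_NH$, the map $k\mapsto\Theta(u_\e,v_\e;k)$ has Lipschitz constant at most $c_N(1+b+|u_\e|_H+|v_\e|_*)$. By Lemma \ref{key}, applied at the points of a finite net, its supremum over this ball tends to $0$ in $L^1(\Omega)$ for each $s>0$. Dominated convergence, followed by $b\to\infty$, proves \eqref{rem0}.

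From \eqref{ito}, \eqref{mono}, \eqref{rem0} and the Gronwall lemma,
\[\limsup_{\e\to0}\ \sup_{t\leq T}\ \E\log(1+|y(t)|_H^2)\leq c\,(\rho_N+\rho_N^2).\]
We let $N\to\infty$. Since the second moments of $y(t)$ are bounded, \eqref{lim} follows.

Next,
\[\int_0^T|y|_H^2\,dt\leq\sup_{t\leq T}|y_N(t)|_H\int_0^T|y|_H\,dt+\int_0^T|y-y_N|_H^2\,dt.\]
By Proposition \ref{apriori} and \eqref{lim}, this gives convergence in probability in $L^2(0,T;H)$. Finally, test the equation for $y$ against $k$. All the terms other than the one in \eqref{limv} tend to zero in probability, and hence so does that one.
\end{proof}

\subsection{The continuum equation}

Let $d=2,3$, fix $\la>0$ and $r_0\in\R$, and let $r$ be given by \eqref{ren}. By a slow motion of the continuum system \eqref{formal} we mean any limit in law in $L^2(0,T;H)$ of the slow motion in \eqref{sys}, as $a\to0$ with $\e$ and $L$ fixed. Such limits exist, because \eqref{ap1} and \eqref{ap2} imply tightness. Recall that $p^L$ is the continuum pressure introduced in Remark \ref{rem}.

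\begin{Corollary}\label{cont}
Assume Hypothesis \ref{H1}, uniformly in $a$. Let $\e\to0$ and $L\to\infty$ in such a way that $p^L\to p$. Then, for all $\la>0$ and $r_0\in\R$, the slow motions of the continuum system converge in law in $L^2(0,T;H)$ to the solution $\bar u$ of \eqref{av}.
\end{Corollary}

\begin{proof}
For each $\e$ choose a mesh $a(\e)\leq a_0(L)$ with two properties. The laws of the lattice and continuum slow motions are within Prokhorov distance $\e$, and $|p_\e-p^L|\leq\e$ on $[-1/\e,1/\e]$. By Remark \ref{rem}, Hypotheses \ref{H2} and \ref{H3} hold along this family, and Theorem \ref{main} applies.
\end{proof}

The same argument works for $d=1$, with $r$ fixed.

\subsection{Averaging at phase coexistence}\label{ex}

Let $d=2,3$ and let $r_0$ be sufficiently negative. Then $\partial p(0)=[-m_0,m_0]$ with $m_0>0$ \cite{GJS,FSS}. As in \eqref{ode}, take $G=0$ and $B\equiv I$, with $0<I<m_0$, and take $u_0=0$. The solution of \eqref{av} is
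\[\bar u\equiv0,\qquad\bar v\equiv I.\]
By Theorem \ref{main}, the slow motion stays at the coexistence value and no relaxation oscillation survives. The macroscopic mean $I$ of the fast field lies strictly between the means $\pm m_0$ of the two phases.

This value is not produced by the classical recipe. For every $\e$, the fast motion frozen at $u=0$ has the unique invariant measure $\nu_0$, whose mean is zero. Averaging against the invariant measures would therefore replace $\partial p$ by its odd single-valued selection, which vanishes at $0$. Any solution of the resulting equation would solve \eqref{av}, and so would vanish identically. But $u\equiv0$ does not solve that equation, since $I\neq0$. Thus the classical averaged equation has no solution here, and the multivalued coefficient in \eqref{av} cannot be avoided.

\end{document}
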